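\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Morse--Smale Dynamics with Dynamic Boundary Conditions]{Generic Morse--Smale Dynamics for Damped Wave Equations with Dynamic Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation
\[
\eps u_{tt}+a(x)u_t-\Delta u+f(x,u)=g(x)
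\]
in a bounded domain $\Omega\subset\R^3$, with the dynamic condition
\[
\partial_{\mathbf n}u+u+b(x)u_t=0
\]
on the boundary. For any interior or boundary damping that makes the linear problem exponentially stable, we prove that the Morse--Smale property is generic with respect to $f$. This was known for constant interior damping, and for variable or boundary damping in one space dimension. For a fixed analytic nonlinearity, such as the derivative of a double-well potential, it suffices to perturb the source $g$ in an arbitrarily small ball. We then consider the hyperbolic relaxation problem $a=b=1$. For an open and dense set of sources and all small $\eps$, the flow on its global attractor is conjugate to that of the limit parabolic problem. The conjugacy preserves time and differs from the identity by $O(\eps)$ in $H^2\times H^1$, which is the optimal order.
\end{abstract}

\maketitle
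\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded, connected, open set with smooth boundary $\Gamma$. This paper concerns the damped wave equation
\begin{equation}\label{pde}
\eps u_{tt}+a(x)u_t-\Delta u+f(x,u)=g(x)\quad\text{in }\Omega,
\end{equation}
with $g\in L^2(\Omega)$, together with the dynamic boundary condition
\begin{equation}\label{bc}
\partial_{\mathbf n}u+u+b(x)u_t=0\quad\text{on }\Gamma .
\end{equation}
Our principal example, called the \emph{model problem}, is the hyperbolic relaxation of a reaction-diffusion equation. In it, $a=b=1$, $\eps\in[0,1]$, and $f=f(u)$ is real analytic with
\begin{equation}\label{growth}
|f''(s)|\le C(1+|s|),\qquad \liminf_{|s|\to\infty}\frac{f(s)}s>-\lambda,\qquad f'(s)\ge-\vartheta ,
\end{equation}
where $\lambda>0$ is the first eigenvalue of the Robin Laplacian. The functions $u^3-ku$ and $k\sin u$ are admissible. For the general problem we use two assumptions.

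\begin{itemize}
\item[(D)] The functions $a,b$ are smooth and nonnegative. Either $\eps>0$ and the semigroup of \eqref{pde}--\eqref{bc} with $f=g=0$ is exponentially stable in $H^1(\Omega)\times L^2(\Omega)$, or $\eps=0$ and $a=b=1$.
\item[(A)] The function $f$ extends smoothly to $\overline\Omega\times O$, for an open set $\R\subset O\subset\C$, and is holomorphic in $u$. There is a ball $\omega\Subset\Omega$ such that, for $x\in\omega$, the function $f_u(x,\cdot)$ is not affine and its group of periods $\Pi$ does not depend on $x$.
\end{itemize}
Assumption (D) allows localized damping and damping on the boundary alone; see \cite{BLR} for geometric criteria. Assumption (A) holds for every analytic $f(u)$ with $f'''\not\equiv0$. It also holds, with $\Pi=\{0\}$, for every polynomial in $u$ of degree at least three with smooth coefficients and constant leading coefficient.

Gal and Shomberg \cite{GS} constructed the global attractors of the model problem, for $g=0$ and $f\in C^2$, and proved their upper semicontinuity at $\eps=0$. Their aim was to compare the relaxed equation with its parabolic limit. Upper semicontinuity does not decide whether the two have the same dynamics, since it allows parts of the parabolic attractor to be lost and says nothing about the flow. This question is governed by the \emph{Morse--Smale property}: all equilibria are hyperbolic, and their stable and unstable manifolds meet transversally. The property cannot always hold. On a ball with $g=0$, for instance, nonradial equilibria come in continua. One therefore asks whether it is generic.

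For scalar parabolic equations on an interval, transversality is automatic \cite{He,An}. In higher dimensions it is generic with respect to $f(x,u)$, by Brunovsk\'y and Pol\'a\v cik \cite{BP} (see also \cite{BJR}), but not with respect to $f(u)$ \cite{Po}. Brunovsk\'y and Raugel \cite{BR} proved genericity with respect to $f(x,u)$ for the wave equation with \emph{constant interior} damping. Joly \cite{Jo} extended this under spectral hypotheses which cover variable and boundary damping in \emph{one} space dimension. These proofs expand a connecting orbit and an adjoint solution in eigenfunctions as $t\to\pm\infty$. No comparable spectral description is available for variable or boundary damping in higher dimensions, and to our knowledge the question has remained open there. Genericity with respect to the source is classical for the hyperbolicity of equilibria \cite{BV}, which is a purely elliptic matter.

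For static boundary conditions, the limit $\eps\to0$ was studied in \cite{HR88,HR90,MS}. The stability theory of Morse--Smale systems in infinite dimensions is developed in \cite{HMO}, and its connection with shadowing and with rates of convergence of attractors in \cite{CP,ACT}.

Our results are as follows.
\begin{itemize}
\item Under (D) alone, the Morse--Smale property is generic with respect to $f\in C^k(\overline\Omega\times\R)$, $k\ge2$ (Theorem \ref{t:generic-f}). This settles the question above.
\item Under (D) and (A), the nonlinearity need not be changed. The property holds after a generic smooth perturbation of $g$ supported in $\overline\omega$ (Theorem \ref{t:generic-g}).
\item For the model problem, the Morse--Smale pairs $(\eps,g)$ form an open set, also at $\eps=0$. Near such a pair the flows on the attractors are conjugate, with a Lipschitz estimate in $(\eps,g)$ (Theorem \ref{t:conj}). Thus, for an open and dense set of sources, the relaxed and the parabolic problems have the same dynamics for all small $\eps$ (Corollary \ref{c:main}).
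\end{itemize}

By Sard's theorem, genericity reduces to showing that a nonzero bounded solution $\psi$ of the adjoint equation along a connecting orbit cannot satisfy $\int_\R\psi(t,x)\dd t=0$ on $\omega$. It is enough to do so for a dense set of sources. We choose sources of finite smoothness that are \emph{rough} in one direction $y$, and regard \eqref{pde} as an evolution equation in $y$ driven by a rough control. An identity that holds for all $y$ then remains true after taking Lie brackets. This principle comes from Norris's lemma in hypoellipticity \cite{No,HP}. We show that the brackets give enough identities to localize $\psi$ in time. No eigenfunction expansion is needed, and the boundary condition does not enter this step. The conjugacy is constructed in the space of complete trajectories, adapting Robbin's approach to structural stability \cite{Ro}.

Section \ref{s:frame} contains the functional framework and the linear theory. Section \ref{s:rough} treats the adjoint equation with a rough source. The genericity theorems are proved in Section \ref{s:generic}, and the singular limit is studied in Section \ref{s:limit}. A lemma on operators with exponentially decaying kernels is given in the Appendix.

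\section{Bounded solutions and transversality}\label{s:frame}

\subsection{The functional framework}

We assume (D) throughout. The norm and product of $L^2(\Omega)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We put $\|w\|_1^2=\|\nabla w\|^2+\|w\|^2_{L^2(\Gamma)}$ and write $\|\cdot\|_2$ for the norm of $H^2(\Omega)$. Let $Q=\R\times\Omega$. The space $L^p_\ul$ has the norm $\sup_{s\in\R}\|h\|_{L^p((s,s+1)\times\Omega)}$, denoted $\|h\|_\ul$ when $p=2$. We say that $h\in L^2_\ul$ \emph{decays exponentially} at $+\infty$ or $-\infty$ if $\|h\|_{L^2((s,s+1)\times\Omega)}$ does.

Define $\sA,\sB:H^1(\Omega)\to H^1(\Omega)^*$ by
\[
\langle \sA w,\phi\rangle=\int_\Omega\nabla w\cdot\nabla\phi+\int_\Gamma w\phi,\qquad
\langle \sB w,\phi\rangle=\int_\Omega aw\phi+\int_\Gamma bw\phi .
\]

\begin{lemma}\label{l:G}
For $h\in L^2_\ul$, the equation $\eps w_{tt}+\sB w_t+\sA w=h$ has a unique solution $w=Gh$ on $\R$ with bounded energy. For some $C,\nu>0$,
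\begin{equation}\label{G1}
\|w(t)\|_1^2+\eps\|w_t(t)\|^2+\int_{t-1}^t\|w_t\|^2\dd s\le C\int_{-\infty}^te^{-\nu(t-s)}\|h(s)\|^2\dd s .
\end{equation}
If also $h_t\in L^2_\ul$, then $w_t=Gh_t$ and
\begin{equation}\label{G2}
\sup_t\big(\|w(t)\|_2+\|w_t(t)\|_1\big)\le C\big(\|h\|_\ul+\|h_t\|_\ul\big).
\end{equation}
When $a=b=1$, the constants are independent of $\eps\in[0,1]$.
\end{lemma}

\begin{proof}
For fixed $\eps>0$, \eqref{G1} follows from (D) and Duhamel's formula. For $a=b=1$, let
\[
N(w)=\eps\|w_t\|^2+\|w\|_1^2+\eps\langle w_t,w\rangle+\tfrac12\langle\sB w,w\rangle .
\]
This is equivalent to $\eps\|w_t\|^2+\|w\|_1^2$, uniformly in $\eps\in[0,1]$. Testing the equation with $2w_t+w$ gives
\begin{equation}\label{N}
\frac{\dd}{\dd t}N(w)+\|w_t\|^2+\|w\|_1^2\le\langle h,2w_t+w\rangle .
\end{equation}
Letting the initial time tend to $-\infty$, we obtain existence, uniqueness and \eqref{G1}. For \eqref{G2}, apply \eqref{G1} to $w_t$ and use elliptic regularity for $\sA w=h-\eps w_{tt}-\sB w_t$.
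\end{proof}

By \eqref{G1}, $G$ and $\partial_tG$ are \emph{local} operators in the sense of the Appendix. Moreover, $G$ is locally compact: if $h_n$ is bounded in $L^2_\ul$ and converges weakly in $L^2_{\rm loc}$, then $Gh_n$ converges strongly in $L^2_{\rm loc}$. On $L^2(Q)$, $G$ is the Fourier multiplier
\[
\widehat G(\tau)=(\sA+i\tau\sB-\eps\tau^2)^{-1}.
\]
Its adjoint $G^*$ is obtained by reversing time and has the same properties. For real $V\in L^\infty(Q)$ we set
\[
D_V=I+VG,\qquad D_V^*=I+G^*V .
\]
Thus $D_V^*\psi=0$ is the adjoint problem
\begin{equation}\label{adj}
\eps\psi_{tt}-a\psi_t-\Delta\psi+V\psi=0\ \text{ in }Q,\qquad \partial_{\mathbf n}\psi+\psi-b\psi_t=0\ \text{ on }\R\times\Gamma .
\end{equation}

We shall also use the spaces
\begin{align*}
\mathcal Z^k&=\{h:\ \partial_t^jh\in L^2_\ul,\ 0\le j\le k\},\\
\mathcal Y&=\{w\in\mathcal Z^3:\ w,w_t\in L^2_\ul(\R;H^2),\ w_{tt}\in L^2_\ul(\R;H^1)\}.
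\end{align*}
By Lemma \ref{l:G}, $G$ and $G^*$ map $\mathcal Z^2$ into $\mathcal Y$. If $w\in\mathcal Y$, then $w\in L^\infty(H^2)\subset L^\infty(Q)$, $w_t\in L^\infty(L^6)\cap L^2_\ul(L^\infty)$ and $w_{tt}\in L^\infty(L^2)$. Hence $w_tw_{tt}$ and $w_t^3$ belong to $L^2_\ul$. Under (A), the map $w\mapsto f(x,w)$ is therefore locally bounded and weakly holomorphic from a complex neighborhood of $\mathcal Y$ into $\mathcal Z^3$. So it is analytic.

\subsection{Regularity of bounded solutions}

Let $f\in C^1(\overline\Omega\times\R)$. A \emph{bounded solution} is a function $u\in L^\infty(Q)$ with $u=G(g-f(x,u))$. Its \emph{potential} is $V=f_u(x,u)$. Analyticity in time of such solutions goes back to Hale and Raugel \cite{HR03}; here it has a short proof.

\begin{lemma}\label{l:reg}
Let $u$ be a bounded solution.
\begin{enumerate}
\item[(i)] The quantity $\sup_t(\|u\|_2+\|u_t\|_1)$ is controlled by $\|g\|$ and by bounds for $f,f_u$ on the range of $u$.
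\item[(ii)] Assume \textup{(A)}. Each $\sup_t\|\partial_t^ku\|_2$ is controlled by $\|g\|$ and $\sup|u|$. If $\psi\in L^2_\ul$ and $D_V^*\psi=0$, then $u$ and $\psi$ extend to bounded holomorphic $H^2$-valued functions on a strip $|\operatorname{Im}t|<\rho$. If $\psi$ decays exponentially, so does each $\|\partial_t^k\psi(t)\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{G1}, $u_t\in L^2_\ul$. Hence $\partial_tf(x,u)\in L^2_\ul$, and \eqref{G2} gives (i).

Suppose that $\partial_t^ju\in L^\infty(H^2)$ for $j<k$, that $\partial_t^ku\in L^\infty(H^1)$, and that $\partial_t^{k+1}u\in L^2_\ul$. This is true for $k=1$. Then $\partial_t^{k+1}f(x,u)\in L^2_\ul$, and Lemma \ref{l:G} gives the same statement for $k+1$. The same induction applies to $\psi=-G^*(V\psi)$. It is linear in $\psi$ and, by \eqref{G1}, preserves exponential decay.

The translates $U(s)=u(\cdot+s)$ and $\Psi(s)=\psi(\cdot+s)$ are now $C^1$ curves in $\mathcal Y$. They solve
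\[
U'=-G\partial_t\big(f(x,U)\big),\qquad \Psi'=-G^*\partial_t\big(f_u(x,U)\Psi\big).
\]
This is an analytic ordinary differential equation in $\mathcal Y\times\mathcal Y$. Its solutions extend holomorphically to a disc around $s=0$, and $\mathcal Y\subset L^\infty(\R;H^2)$.
\end{proof}

In particular, bounded solutions are uniformly H\"older continuous on $\overline Q$.

We use the classical unique continuation theorem \cite[\S17.2]{Ho}: an $H^2_{\rm loc}$ solution of $|\Delta w|\le C(|w|+|\nabla w|)$ in a connected open set is zero if it vanishes on an open subset. Extension by zero gives the same conclusion when the Cauchy data vanish on an open part of the boundary. Analyticity in time transfers this to our equations; compare \cite{JL}.

\begin{lemma}\label{l:ucp}
In the setting of Lemma \ref{l:reg}\textup{(ii)}, let $w=\psi$ or $w=u_t$. Suppose that $w=0$ on $\R\times U$ with $U\subset\Omega$, or that $w=\partial_{\mathbf n}w=0$ on $\R\times U$ with $U\subset\Gamma$, where $U$ is nonempty and open. Then $w=0$.
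\end{lemma}

\begin{proof}
The equation and the vanishing persist for $t=\sigma+is$ in a strip. There $w_{tt}=w_{\sigma\sigma}=-w_{ss}$, so
\[
w_{\sigma\sigma}+(1+\eps)w_{ss}+\Delta w=\pm aw_\sigma+Vw .
\]
After rescaling $s$, elliptic unique continuation applies in the variables $(\sigma,s,x)$.
\end{proof}

\subsection{The linearization along a connecting orbit}

\begin{lemma}\label{l:fred}
Let $V_\pm\in L^\infty(\Omega)$ be real, with $\sA+V_\pm$ injective.
\begin{enumerate}
\item[(i)] The operators $D_{V_\pm}$ are invertible on $L^2(Q)$.
\item[(ii)] If $V(t)\to V_+$ in $L^\infty(\Omega)$ as $t\to+\infty$, then the elements of $L^2_\ul$ annihilated by $D_V$ or $D_V^*$ decay exponentially at $+\infty$. The same holds at $-\infty$.
\item[(iii)] If $V(t)\to V_\pm$ as $t\to\pm\infty$, then $D_V$ is Fredholm on $L^2(Q)$, and
\[
D_V(L^2_\ul)=\Big\{h\in L^2_\ul:\ \int_Qh\psi=0\text{ for all }\psi\in\ker D_V^*\Big\}.
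\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $(\sA+V_++i\tau\sB-\eps\tau^2)w=0$ with $\tau\in\R\setminus\{0\}$. Testing with $\bar w$ gives $aw=0$ in $\Omega$ and $bw=0$ on $\Gamma$. Since $(a,b)\ne0$, either $w$ vanishes on an open set or it has zero Cauchy data on an open part of $\Gamma$. So $w=0$.

By the Fredholm alternative, $I+V_+\widehat G(\tau)$ is invertible on $L^2(\Omega)$ for every real $\tau$. It is continuous in $\tau$. It tends to $I$ at infinity, because \eqref{G1} gives $\|\widehat G(\tau)\|\le C/|\tau|$. Plancherel's theorem gives (i).

(ii) Let $\widetilde V_+$ equal $V$ for $t>T$ and $V_+$ for $t\le T$. For large $T$, $D_{\widetilde V_+}$ is invertible, and its inverse is local by Lemma \ref{l:local}. If $D_V\xi=0$ or $D_V^*\psi=0$, then
\[
\xi=D_{\widetilde V_+}^{-1}\big((\widetilde V_+-V)G\xi\big),\qquad \psi=(D^*_{\widetilde V_+})^{-1}G^*\big((\widetilde V_+-V)\psi\big),
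\]
respectively. In both cases a local operator acts on a function that vanishes for $t>T$.

(iii) Let $\one_\pm$ be multiplication by the indicator of $\{\pm t>0\}$. Since $G$ is local and locally compact, $[G,\one_\pm]$ and $(V-V_\pm)\one_\pm G$ are compact on $L^2(Q)$. Hence $D_{V_+}^{-1}\one_++D_{V_-}^{-1}\one_-$ inverts $D_V$ modulo compact operators.

By (ii), $D_V(L^2_\ul)$ is orthogonal to $\ker D_V^*$. Conversely, let $h\in L^2_\ul$ be orthogonal to $\ker D_V^*$, and put $\xi_\pm=D_{\widetilde V_\pm}^{-1}\one_\pm h$, with $\widetilde V_-$ defined like $\widetilde V_+$. Then
\[
D_V(\xi_++\xi_-)-h=\sum_\pm(V-\widetilde V_\pm)G\xi_\pm
\]
decays exponentially at both ends and is orthogonal to $\ker D_V^*$. So it belongs to $D_V(L^2(Q))$.
\end{proof}

\begin{definition}\label{d:MS}
An equilibrium $e$ is \emph{hyperbolic} if $\sA+f_u(x,e)$ is injective. A \emph{connection} is a nonconstant bounded solution $u$ that converges to equilibria $e^\pm$ as $t\to\pm\infty$. It is \emph{transverse} if $D_V$ is onto $L^2(Q)$, where $V=f_u(x,u)$. The problem has the \emph{Morse--Smale property} if all bounded equilibria are hyperbolic and all connections are transverse.
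\end{definition}

Convergence to $e^\pm$ in $L^2(\Omega)$ implies uniform convergence, by Lemma \ref{l:reg}. We record two consequences of Lemma \ref{l:fred}.

First, an equilibrium is hyperbolic if and only if its operator $D_V$ is onto. Indeed, an element of $\ker(\sA+V)$ is a time-independent solution of $D_V^*\psi=0$. By Lemma \ref{l:local}, its existence prevents $D_V^*$ from being bounded below on $L^2(Q)$.

Second, a connection between hyperbolic equilibria converges exponentially. For $w=u-e^+$ we have $w=-G(Ww)$, where $W=\int_0^1f_u(x,e^++\theta w)\dd\theta$. Hence $D_W(Ww)=0$, and part (ii) applies.

\begin{remark}\label{r:geom}
Suppose that $|f_{uu}|\le C(1+|u|)$, so that the problem defines a $C^1$ local semiflow on the energy space. Then Definition \ref{d:MS} implies the usual geometric property, for the following reasons.

The linearized semigroup at an equilibrium is a compact perturbation of an exponentially stable one. At a hyperbolic equilibrium it has no imaginary eigenvalues, by the proof of Lemma \ref{l:fred}(i).

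Every connecting orbit in the energy space is a bounded solution. Indeed, $w=u(\cdot+s)-u$ solves $w=-G(Ww)$ with $W=\int_0^1f_u(x,u+\theta w)\dd\theta$. The range of $u$ is precompact in $H^1$. Hence, uniformly in $s$, $W$ is the sum of a term that is small in $L^\infty(L^3)$ and a bounded term. Now \eqref{G1} gives $\sup_t(\|w\|_1+\sqrt\eps\|w_t\|)\le C\|w\|_\ul\le C|s|$, and elliptic regularity gives $u\in L^\infty(H^2)$.

Finally, the tangent spaces to the unstable and stable manifolds at a large time $T$ consist of the data of linearized solutions that are bounded for $t\le T$ and for $t\ge T$, respectively; see \cite{BR}. Given any data at time $T$, let $v$ solve the free linear problem for $t\ge T$ with these data, and put $v=0$ for $t<T$. Solve $D_V\xi=-Vv$ in $L^2(Q)$, and let $w=G\xi$. Then $w$ on $t\le T$ and $v+w$ on $t\ge T$ are bounded linearized solutions. Their data at $T$ differ by the given data. So the two tangent spaces span the phase space.
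\end{remark}

\section{The adjoint equation with a rough source}\label{s:rough}

Write $x=(y,\bar x)$, $\bar x=(x_2,x_3)$ and $z=(t,\bar x)$. Let $\chi_1=1$, $\chi_2=x_2$, $\chi_3=x_3$. Choose distinct points $y_{j,n}$, $j=1,2,3$, $n\ge1$, such that each of the three sequences is dense in a bounded interval containing the projection of $\Omega$. For an integer $d\ge1$ and $\eta>0$, let $r_j\in C^d(\R)$ satisfy
\[
r_j^{(d)}(y)=\eta\sum_n2^{-n}|y-y_{j,n}| .
\]
We call $g$ \emph{rough} in a box $B=I\times\bar B\subset\omega$ if, for some $d$ and $\eta$,
\begin{equation}\label{rough}
g=g_0(x)+\sum_{j=1}^3r_j(y)\chi_j(\bar x)\quad\text{in }B,\qquad g_0\in C^\infty(B).
\end{equation}
Here $I$ is an open interval and $\bar B$ is an open rectangle. The only property of the $r_j$ that we use is the following, valid on every subinterval of $I$:
\begin{equation}\label{norris}
\alpha_0+\sum_{j=1}^3\alpha_jr_j=0,\quad\alpha_0,\dots,\alpha_3\in C^{d+1}\quad\Longrightarrow\quad\alpha_0=\dots=\alpha_3=0 .
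\end{equation}
Indeed, differentiating $d$ times shows that $\sum_j\alpha_jr_j^{(d)}\in C^1$. The jump of its derivative at $y_{j,n}$ is $2^{1-n}\eta\,\alpha_j(y_{j,n})$. So $\alpha_j$ vanishes on a dense set.

This section is devoted to the following theorem.

\begin{theorem}\label{t:key}
Assume \textup{(D)} and \textup{(A)}, and let $g$ be rough in $B$. Let $u$ be a connection between hyperbolic equilibria, and let $\psi\in\ker D_V^*$. If
\begin{equation}\label{mel}
\int_\R\psi(t,x)\dd t=0\quad\text{for all }x\in B,
\end{equation}
then $\psi=0$.
\end{theorem}

We first observe that $e^+\ne e^-$. With $F=\int_0^uf$, the energy satisfies
\begin{equation}\label{energy}
\frac{\dd}{\dd t}\Big\{\eps\|u_t\|^2+\|u\|_1^2+2\int_\Omega(F(x,u)-gu)\Big\}=-2\langle\sB u_t,u_t\rangle .
\end{equation}
If $e^+=e^-$, then $au_t=0$ in $Q$ and $bu_t=0$ on $\R\times\Gamma$. Lemma \ref{l:ucp} would give $u_t=0$. By elliptic unique continuation, $e^+-e^-$ vanishes on no open set. Shrinking $B$, we may thus assume that
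\begin{equation}\label{distinct}
e^+(x)\ne e^-(x)\quad\text{for all }x\in B .
\end{equation}

\subsection{The equation as an evolution in $y$}

Put $L=\eps\partial_t^2+a\partial_t-\bar\Delta$, where $\bar\nabla$ and $\bar\Delta$ act in $\bar x$. Let $L^*$ be its formal adjoint in $z$. In $\R\times B$,
\begin{equation}\label{ode}
u_{yy}=Lu+f(x,u)-g,\qquad \psi_{yy}=L^*\psi+V\psi .
\end{equation}

All $\bar x$-derivatives of $g$ are locally bounded in $B$. We start from Lemma \ref{l:reg} and apply interior $H^2$ estimates for $\Delta$ at fixed $t$, by induction on the number of $\bar x$-derivatives. This shows that every $\partial_z^\alpha u$ is bounded in $H^2_{\rm loc}(B)$, uniformly in $t$, and that every $\partial_z^\alpha\psi$ decays exponentially in $H^2_{\rm loc}(B)$.

Shrink $B$ once more. Then $u,u_y$ are continuous in $y$, with values in the smooth functions of $z$ having bounded derivatives. The same holds for $\psi,\psi_y$, with exponentially decaying derivatives. By \eqref{ode}, all four functions are of class $C^{d+1}$ in $y$ in this sense.

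A \emph{differential function} is a smooth function $R$ of $(t,x)$ and of finitely many independent variables $u_\alpha,p_\alpha$. These stand for $\partial_z^\alpha u$ and $\partial_z^\alpha p$. It is evaluated \emph{along the solution} by setting $p=u_y$. A \emph{field} is a pair $Z=(Z^1,Z^2)$ of differential functions without explicit dependence on $t$. It acts as the derivation
\[
Z(R)=\sum_\alpha\Big(\frac{\partial R}{\partial u_\alpha}\,\partial_z^\alpha Z^1+\frac{\partial R}{\partial p_\alpha}\,\partial_z^\alpha Z^2\Big),
\]
where $\partial_z^\alpha$ denotes total derivatives. The commutator of two such derivations is the derivation of $[Y,Z]=Y(Z)-Z(Y)$. Set
\[
X=(p,\ Lu+f(x,u)-g_0),\qquad A_h=(0,h),\qquad \delta Z=[Z,X]-\partial_yZ ,
\]
where $\partial_y$ acts on the explicit dependence on $y$. The map $\delta$ is a derivation of the bracket. Along the solution,
\begin{equation}\label{chain}
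\frac{\dd}{\dd y}R=\partial_yR+X(R)-\sum_jr_j\,A_{\chi_j}(R).
\end{equation}

Let $\fg$ be the smallest Lie algebra of fields that contains $A_{\chi_1},A_{\chi_2},A_{\chi_3}$ and is invariant under $\delta$. For a field $Z$ with compact support in $\bar x\in\bar B$, define along the solution
\[
\langle Z\rangle(y)=\int_{\R\times\bar B}(\psi Z^2-\psi_yZ^1)\dd z .
\]
We call $Z$ \emph{null} if $\langle Z\rangle=0$ on $I$.

\begin{lemma}\label{l:bracket}
Let $Y\in\fg$.
\begin{enumerate}
\item[(i)] If $Z$ is null, so is $[Y,Z]$.
\item[(ii)] If $R$ vanishes along the solution on an open subset of $\R\times B$, so does $Y(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $Z(X)=(Z^2,(L+f_u)Z^1)$. Integrating by parts in $z$ and using \eqref{ode}, we obtain
\[
\langle Z(X)\rangle=\int(\psi_{yy}Z^1-\psi_yZ^2)\dd z .
\]
Together with \eqref{chain}, this gives
\[
\frac{\dd}{\dd y}\langle Z\rangle=-\langle\delta Z\rangle-\sum_jr_j\,\langle[A_{\chi_j},Z]\rangle .
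\]
The four pairings on the right are $C^{d+1}$ functions of $y$. If $Z$ is null, \eqref{norris} shows that $\delta Z$ and $[A_{\chi_j},Z]$ are null. The fields $Y$ with property (i) form a Lie algebra, by the Jacobi identity. This algebra is invariant under $\delta$, since $[\delta Y,Z]=\delta[Y,Z]-[Y,\delta Z]$. Hence it contains $\fg$.

(ii) Apply \eqref{norris} to \eqref{chain} at fixed $z$. The set of functions $R$ vanishing on the given open set is invariant under $\partial_y+X$ and under each $A_{\chi_j}$. The commutator of $Y$ with $\partial_y+X$ is the derivation of $\delta Y$, and we conclude as before.
\end{proof}

\subsection{Computation of the brackets}

In this subsection a prime denotes $\partial_u$, and $q=f_u(x,u)$. For $H=H(x,u,p)$, put $X_H=(H_p,-H_u)$. Then
\[
[X_H,X_K]=X_{\{H,K\}},\qquad\{H,K\}=H_pK_u-H_uK_p .
\]
Let $\mathcal S$ be the smallest vector space of functions $h(x,u)$ that contains $1$ and $q$ and is closed under $(h,k)\mapsto(hk)'$. On $B$, its elements are analytic and $\Pi$-periodic in $u$.

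Let $\mathfrak h$ be the set of functions $H(x,u,p)$, polynomial in $p$ and analytic in $u$, such that $X_H$ belongs to $\fg$ and is $\Pi$-periodic in $u$. It is closed under $\{\cdot,\cdot\}$.

\begin{lemma}\label{l:compute}
For $h\in\mathcal S$, the fields $A_h$ and $Y_h:=\delta A_h=(h,-h'p-h_y)$ belong to $\fg$. The field $\delta^3A_{\chi_j}$ has first component $\chi_jq$. Moreover, $\mathfrak h$ contains a function of the form
\[
-12(q')^3p^2+h_1(x,u)p+h_0(x,u).
\]
\end{lemma}

\begin{proof}
For arbitrary functions $h,k$ of $(x,u)$, the definitions give
\begin{equation}\label{basic}
\delta A_h=Y_h,\qquad [Y_h,A_k]=A_{(hk)'},\qquad \delta Y_{\chi_j}=A_{\chi_jq}.
\end{equation}
The last identity uses $L\chi_j=0$. This proves the first two assertions.

For the third, put $B_h=X_{hp}=(h,-h'p)$. Let $\mathcal U$ be the Lie algebra of fields $B_h+A_k$, with $h,k$ arbitrary smooth functions of $(x,u)$. For a function $n(x,u)$ set
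\[
R_n=2nLu+n'\Theta-2\bar\nabla n\cdot\bar\nabla u,\qquad\Theta=\eps u_t^2-|\bar\nabla u|^2,\qquad C_n=(0,R_n).
\]
Here $\bar\nabla n$ is the explicit derivative in $\bar x$. Let $\equiv$ denote equality modulo functions of $(x,u)$. The chain rule gives
\[
Lh\equiv h'Lu+h''\Theta-2\bar\nabla h'\cdot\bar\nabla u ,
\]
and therefore
\begin{equation}\label{Rn}
Lh+h'Lu\equiv R_{h'},\qquad h'Lk+k'Lh\equiv R_{h'k'} .
\end{equation}

If $R$ does not depend on the $p_\alpha$, then $[A_k,(0,R)]=0$ and $[B_k,(0,R)]=(0,B_k(R)+k'R)$. Taking $R=Lu$ shows that $[B_k,(0,Lu)]=C_{k'}$ modulo $\mathcal U$. Next take $R=R_n$, and write $n=h'$. By \eqref{Rn},
\begin{align*}
B_k(R_n)+k'R_n&\equiv L(nk)+n'kLu+nLk+k'(Lh+nLu)\\
&=\big(L(nk)+(nk)'Lu\big)+\big(h'Lk+k'Lh\big)\equiv R_{kn'+2k'n}.
\end{align*}

Say that a field has \emph{symbol} $(m,n)$ if it equals $X_{mp^2}+C_n$ modulo $\mathcal U$. We have
\[
X=X_{p^2/2}+(0,Lu)+A_{f-g_0},\qquad \{kp,mp^2\}=(km'-2k'm)p^2 .
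\]
We thus obtain two rules:
\begin{itemize}
\item $\delta Y_k$ has symbol $(-k',k')$;
\item if $Z$ has symbol $(m,n)$, then $[Y_k,Z]$ has symbol $(km'-2k'm,\ kn'+2k'n)$.
\end{itemize}
For $h,k\in\mathcal S$, it follows that the field
\[
T_{h,k}=\tfrac12\big([Y_h,\delta Y_k]+[Y_k,\delta Y_h]-\delta Y_{(hk)'}\big)\in\fg
\]
has symbol $(3h'k',h'k')$. Since $qq'\in\mathcal S$, the field
\[
[Y_q,T_{q,q}]-2T_{q,qq'}
\]
belongs to $\fg$. The second component of its symbol is
\[
q\big((q')^2\big)'+2(q')^3-2q'(qq')'=0,
\]
and the first is
\[
3q\big((q')^2\big)'-6(q')^3-6q'(qq')'=-12(q')^3 .
\]
So this field is $X_H$, with $H$ of the stated form.

It remains to check periodicity. The only ingredient that may fail to be $\Pi$-periodic is the term $A_{\tilde f}$ in $X$, where $\tilde f=f-g_0$. By \eqref{basic}, it contributes to $T_{h,k}$ the field $A_l$ with
\[
2l=\big(h(k\tilde f)'+k(h\tilde f)'-(hk)'\tilde f\big)'=2(hkq)' .
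\]
This function is periodic.
\end{proof}

\begin{lemma}\label{l:dense}
For $x\in B$, the closure of $\mathcal S_x=\{h(x,\cdot):h\in\mathcal S\}$ in $C^\infty(\R)$ contains all smooth $\Pi$-periodic functions.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the complexification of this closure. It is stable under complex conjugation and under $(h,k)\mapsto(hk)'$. It is also invariant under translations. Indeed, let a compactly supported distribution $T$ annihilate $\mathcal S_x$, and let $h\in\mathcal S_x$. Then $s\mapsto T(h(\cdot+s))$ is analytic and has zero Taylor series at $0$.

By the theorem of Schwartz \cite{Sc}, a closed translation invariant subspace of $C^\infty(\R;\C)$ is the closed span of the functions $u^je^{\zeta u}$ that it contains. The set $\Lambda=\{\zeta\in\C:e^{\zeta u}\in\mathcal B\}$ is closed, contains $0$, and is stable under addition and conjugation. We distinguish three cases.

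If $\Lambda\not\subset i\R$, then $\mathcal B$ contains all polynomials in $e^{\zeta u}$ for some real $\zeta\ne0$. These are dense in $C^\infty(\R;\C)$. Otherwise $\Lambda$ is a closed subgroup of $i\R$. If $\Lambda=i\R$, then $\mathcal B$ is again the whole space.

If $\Lambda=\{0\}$, then $\mathcal B$ is spanned by polynomials. Since $q(x,\cdot)$ is not affine, $u^2\in\mathcal B$. The identity $(u^2u^j)'=(j+2)u^{j+1}$ then gives all polynomials.

Finally, let $\Lambda=i\beta\mathbb Z$ with $\beta>0$. Suppose that $\mathcal B$ contains some $u^je^{\zeta u}$ with $j\ge1$. Then it contains $ue^{\zeta u}$ and its conjugate, and hence $u$. By induction it contains all $u^je^{i\beta u}$, whose span is dense. If there is no such function, $\mathcal B$ is the space of all $2\pi/\beta$-periodic functions. Since $q(x,\cdot)\in\mathcal B$, we then have $2\pi/\beta\in\Pi$, and the claim follows in this case too.
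\end{proof}

\begin{lemma}\label{l:moments}
Assume \eqref{mel}. For every $x\in B$ and every integer $N$ there is a closed discrete set $S\subset\R$ with the following property. If $K(u,p)=\sum_{i\le N}h_i(u)p^i$, where the $h_i$ are smooth, $\Pi$-periodic and zero near $S$, then
\begin{equation}\label{moments}
\int_\R\big(\psi\,K_u(u,u_y)+\psi_y\,K_p(u,u_y)\big)(t,x)\dd t=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\bar B)$. By \eqref{mel}, $\chi X_u=-A_\chi$ is null. For $H\in\mathfrak h$ and $h\in\mathcal S$ we have
\[
[X_H,\chi X_u]=\chi X_{H_p},\qquad[A_h,\chi X_K]=\chi X_{hK_p}.
\]
By Lemma \ref{l:bracket}(i), $\chi X_K$ is null for $K=h\,\partial_p^jH$ and $j\ge2$. Since $\chi$ is arbitrary, \eqref{moments} holds for these $K$ at every $x\in B$. Now fix $x$. By Lemma \ref{l:dense}, we may replace $h$ by any smooth $\Pi$-periodic function of $u$.

Let $M_k$ be the space of coefficients of $p^k$, at this $x$, of the elements of $\mathfrak h$ of degree at most $k$ in $p$. By Lemma \ref{l:compute}, $M_2$ contains $m=(q')^3\not\equiv0$. Bracketing with $Y_h$ shows that it contains $hm'-2h'm$ for all $h\in\mathcal S_x$. On analytic functions, the map $h\mapsto hm'-2h'm$ has a kernel of dimension at most one. Since $\mathcal S_x$ is infinite dimensional, so is $M_2$.

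If $0\ne n\in M_k$, the Poisson bracket gives a linear map $m\mapsto2mn'-km'n$ from $M_2$ to $M_{k+1}$. Its kernel also has dimension at most one. Thus $M_k\ne\{0\}$ for all $k\ge2$.

Choose $H\in\mathfrak h$ of degree $N+2$ whose leading coefficient $n$ is not identically zero at $x$. Let $S$ be the zero set of $n$. The polynomials $\partial_p^jH$, $2\le j\le N+2$, have periodic coefficients and degrees $N,\dots,0$. Their leading coefficients are nonzero multiples of $n$. Hence every $K$ in the statement is a sum of terms $h\,\partial_p^jH$ with smooth periodic $h$.
\end{proof}

\subsection{Localization in time}

\begin{proof}[Proof of Theorem \ref{t:key}]
\emph{Step 1.} Fix $x_0\in B$. The analytic function $u(\cdot,x_0)$ has countably many critical values, and $\Pi$ is discrete. By \eqref{distinct}, we can choose $c_0$ between $e^-(x_0)$ and $e^+(x_0)$ that is not congruent, modulo $\Pi$, to either of them or to a critical value.

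Recall that $u(t)\to e^\pm$ uniformly. By the implicit function theorem, for $(c,x)$ near $(c_0,x_0)$ the solutions $t$ of $u(t,x)\in c+\Pi$ are given by finitely many distinct $C^1$ functions
\[
t_1(c,x),\dots,t_n(c,x).
\]
At these times $u_t\ne0$. We label them so that $u(t_1,x)=c$, and put $P_j(c,x)=u_y(t_j(c,x),x)$.

\emph{Step 2.} We claim that, for $j\ge2$, $P_j$ and $P_1$ agree on no open set. Suppose otherwise, and let $\sigma(t,x)=t_j(u(t,x),x)$. On a small box of points $(t,x)$ we then have $\sigma\ne t$ and
\[
u(\sigma,x)=u(t,x)+\ell,\qquad u_y(\sigma,x)=u_y(t,x),
\]
for some $\ell\in\Pi$. Differentiating the first identity in $y$ gives $\sigma_y=0$. Thus $\sigma=\sigma(z)$ is smooth, with $\sigma_t\ne0$.

Put $T=\sigma_t^{-1}\partial_t$. The function $u(\sigma(z),x)$ solves the first equation of \eqref{ode} with $L$ replaced by
\[
\widetilde L=\eps T^2+aT-\sum_{i=2,3}(\partial_i-\sigma_{x_i}T)^2 .
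\]
Since $\ell$ is a period of $f_u$, the difference $\kappa=f(x,u+\ell)-f(x,u)$ depends only on $x$. Subtracting the two equations, we get $Eu+\kappa=0$ on the box, where
\[
E=\widetilde L-L=\alpha\,\partial_t^2+\sum_{i=2,3}\beta_i\,\partial_i\partial_t+\gamma\,\partial_t,\qquad\beta_i=2\sigma_{x_i}/\sigma_t ,
\]
and the coefficients are smooth.

Apply Lemma \ref{l:bracket}(ii) to $R=Eu+\kappa$, with the fields of Lemma \ref{l:compute}. Along the solution,
\[
E(\chi_iq)=0\quad(i=1,2,3),\qquad E(h)=0\quad(h\in\mathcal S).
\]
For $i=2,3$, it follows that $0=E(x_iq)-x_iE(q)=\beta_iq'u_t$. The factor $q'u_t$ is nonzero on a dense set. So $\beta_i=0$, that is, $\sigma=\sigma(t)$.

Now $0=E(h)=h'Eu+\alpha h''u_t^2$ for all $h\in\mathcal S$. By Lemma \ref{l:dense}, $\alpha=0$ and $Eu=0$. Hence $\gamma=0$ as well, and
\[
\eps(T^2-\partial_t^2)+a(T-\partial_t)=0 .
\]
If $\eps>0$, this gives $\sigma_t=\pm1$. If $\eps=0$, then $a=1$ and $\sigma_t=1$. So $\sigma=t+\tau$ with $\tau\ne0$, or $\sigma=\tau-t$.

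By analyticity, the identity $u(\sigma(t),x)=u(t,x)+\ell$ extends to all $t\in\R$. In the first case, letting $t\to\infty$ gives $\ell=0$, so $u(\cdot,x)$ is periodic. In the second case, letting $t\to\pm\infty$ gives $e^-=e^++\ell$ and $e^+=e^-+\ell$ at $x$. Both cases contradict \eqref{distinct}, and the claim is proved.

\emph{Step 3.} By Step 2, there is an open box $J_0\times U$ of points $(c,x)$ on which $P_j\ne P_1$ for all $j\ge2$. Fix $x\in U$, and let $S$ be given by Lemma \ref{l:moments} with $N=2n-1$. Choose an open interval $J\subset J_0\setminus S$ that is disjoint from its nontrivial translates by $\Pi$. For $h_0,h_1\in C_c^\infty(J)$, define
\[
K(c,p)=\big(h_0(c)+h_1(c)(p-P_1(c))\big)\prod_{j=2}^n\Big(\frac{p-P_j(c)}{P_1(c)-P_j(c)}\Big)^2
\]
for $c\in J$. Extend it $\Pi$-periodically, and by zero outside $J+\Pi$. The set $S$ is $\Pi$-invariant, so \eqref{moments} applies.

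The gradient of $K$ vanishes on the graphs $p=P_j(c)$, $j\ge2$. Hence only the time interval $t_1(J,x)$ contributes to \eqref{moments}. Taking $h_0=0$ gives
\[
\int h_1(u)\big(\psi_y-P_1'(u)\psi\big)\dd t=0
\]
over this interval. So $\psi_y=P_1'(u)\psi$ there. Next take $h_1=0$. Since $K(c,P_1(c))=h_0(c)$, we get
\[
\int_{t_1(J,x)}\psi\,h_0'(u)\dd t=0\quad\text{for all }h_0\in C_c^\infty(J).
\]
Therefore $\psi=k\,u_t$ on $t_1(J,x)$, for a constant $k=k(x)$. By analyticity this holds for all $t$. Integrating in $t$ and using \eqref{mel}, we find $k\,(e^+(x)-e^-(x))=0$, so $k=0$.

We have shown that $\psi=0$ on $\R\times U$. Lemma \ref{l:ucp} gives $\psi=0$.
\end{proof}

\section{Genericity of the Morse--Smale property}\label{s:generic}

Let $C_0^\infty(\overline\omega)$ be the Fr\'echet space of smooth functions supported in $\overline\omega$. A set is \emph{residual} if it contains a countable intersection of open dense sets.

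\begin{theorem}\label{t:generic-g}
Assume \textup{(D)} and \textup{(A)}. The sources $g$ for which \eqref{pde}--\eqref{bc} has the Morse--Smale property form a residual subset of $L^2(\Omega)$. If $g_*\in L^2(\Omega)$ is smooth in $\omega$, for example $g_*=0$, they also form a residual subset of $g_*+C_0^\infty(\overline\omega)$.
\end{theorem}

\begin{theorem}\label{t:generic-f}
Assume \textup{(D)}, and let $g=0$ and $k\ge2$. The nonlinearities $f$ for which \eqref{pde}--\eqref{bc} has the Morse--Smale property form a residual subset of $C^k(\overline\Omega\times\R)$, endowed with the Whitney topology.
\end{theorem}

For an integer $m\ge1$, let $\mathcal C_m(f,g)$ be the set of bounded solutions $u$ such that, for some equilibria $e^\pm$,
\[
|u|\le m,\qquad\|u(t)-e^\pm\|\le me^{-|t|/m}\quad\text{for }\pm t\ge0 .
\]
This set includes the equilibria with $|e|\le m$. Let $\mathcal O_m$ be the set of pairs $(f,g)$ such that $D_V$ is onto $L^2(Q)$ for all $u\in\mathcal C_m(f,g)$. By the observations after Definition \ref{d:MS}, the Morse--Smale pairs are exactly the elements of $\bigcap_m\mathcal O_m$.

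\begin{lemma}\label{l:open}
Let $(f_n,g_n)\to(f,g)$ in $C^1(\overline\Omega\times[-m,m])\times L^2(\Omega)$. Every sequence $u_n\in\mathcal C_m(f_n,g_n)$ has a subsequence that converges uniformly on $Q$ to an element of $\mathcal C_m(f,g)$. Consequently, $\mathcal O_m$ is open in this topology.
\end{lemma}

\begin{proof}
Lemma \ref{l:reg}(i) gives locally uniform convergence of a subsequence, and the limit is a bounded solution. Interpolating the decay condition with the $H^2$ bound makes the convergence uniform. The potentials then converge in $L^\infty(Q)$, and surjective operators form an open set.
\end{proof}

\begin{lemma}\label{l:sard}
Assume \textup{(A)}, and let $g$ be rough in a box $B\subset\omega$. There are arbitrarily small $\gamma\in C_c^\infty(\omega)$ with $(f,g+\gamma)\in\mathcal O_m$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Consider the map
\[
(e,\gamma)\mapsto-\Delta e+f(x,e)-g-\gamma\in L^2(\Omega),
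\]
where $e$ lies in the domain of the Robin Laplacian and $\gamma$ lies in a finite dimensional space $W\subset C_c^\infty(\omega)$. At an equilibrium, the derivative in $e$ is self-adjoint and Fredholm. No nonzero element of its kernel vanishes on $\omega$. So the map is a submersion at $(e,0)$ for a suitable $W$.

The equilibria with $|e|\le m$ form a compact set, so one space $W$ serves for all of them. Near this set, the zeros of the map form a smooth finite dimensional manifold. For small $\gamma$, this manifold contains all equilibria with $|e|\le m$. Almost every $\gamma$ is a regular value of its projection onto $W$, by Sard's theorem. For such $\gamma$, these equilibria are hyperbolic.

Adding $\gamma$ preserves \eqref{rough}. We may therefore assume that all equilibria with $|e|\le m$ are hyperbolic. This remains true under further small perturbations.

\emph{Step 2.} Consider the analytic map
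\[
\Phi:\mathcal Z^2\times W\to\mathcal Z^2,\qquad\Phi(\xi,\gamma)=\xi+f(x,G\xi)-g-\gamma .
\]
A bounded solution $u$ with source $g+\gamma$ corresponds to the zero $\xi=g+\gamma-f(x,u)$. There $D_\xi\Phi=D_V$.

All time derivatives of $V$ are bounded, so $VG$ maps $\mathcal Z^j$ into $\mathcal Z^{j+1}$. Hence $\xi\in L^2_\ul$ and $D_V\xi\in\mathcal Z^2$ imply $\xi\in\mathcal Z^2$. Let $u\in\mathcal C_m(f,g)$. By Lemma \ref{l:fred}, $D_V$ is Fredholm on $\mathcal Z^2$, and its range is the annihilator of $\ker D_V^*$. This kernel is trivial when $u$ is an equilibrium. When $u$ is a connection, Theorem \ref{t:key} shows that no nonzero $\psi\in\ker D_V^*$ satisfies
\[
\int_Q\psi\gamma=0\quad\text{for all }\gamma\in C_c^\infty(\omega).
\]
So $\Phi$ is a submersion at $(\xi,0)$ for a suitable finite dimensional $W$.

The convergence in Lemma \ref{l:open}, with $f_n=f$, implies convergence of the corresponding $\xi_n$ in $\mathcal Z^2$. This follows by interpolation with the bounds of Lemma \ref{l:reg}(ii). As in Step 1, one space $W$ therefore serves for all of $\mathcal C_m(f,g)$. For small $\gamma\in W$, the set $\mathcal C_m(f,g+\gamma)$ corresponds to points of a smooth finite dimensional manifold of zeros of $\Phi$.

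Let $\gamma$ be a small regular value of the projection of this manifold onto $W$. For every $u\in\mathcal C_m(f,g+\gamma)$, $D_V$ is then onto $\mathcal Z^2$. Hence $\ker D_V^*=\{0\}$, and $D_V$ is onto $L^2(Q)$ by Lemma \ref{l:fred}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:generic-g}]
By Lemma \ref{l:open}, it suffices to prove that $\{g:(f,g)\in\mathcal O_m\}$ is dense. Let $g$ be smooth in $\omega$, and let $d\ge1$. Choose $\theta\in C_c^\infty(\omega)$ equal to $1$ on a box. The source $g+\theta\sum_jr_j\chi_j$ is rough in that box. The perturbation is as small as we wish in $C^d$, by the choice of $\eta$ and of the constants of integration.

Lemma \ref{l:sard} now gives an arbitrarily small perturbation in $C^d_c(\omega)$ that moves $(f,g)$ into $\mathcal O_m$. Since $\mathcal O_m$ is open, we may mollify this perturbation. As $d$ is arbitrary, density follows in both spaces.
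\end{proof}

\begin{proof}[Proof of Theorem \ref{t:generic-f}]
Again, only density needs proof. Approximate $f$ in $C^k(\overline\Omega\times[-m-1,m+1])$ by a polynomial $f_1$ in $(x,u)$, of degree at least three in $u$ and with constant leading coefficient in $u$. It satisfies (A). By Theorem \ref{t:generic-g}, $(f_1,\gamma)\in\mathcal O_m$ for some arbitrarily small smooth $\gamma$.

Let $\theta\in C_c^\infty(-m-1,m+1)$ equal $1$ near $[-m,m]$. The function
\[
f_2=f+\theta(u)(f_1-\gamma-f)
\]
is close to $f$ in the Whitney topology, and $(f_2,0)\in\mathcal O_m$.
\end{proof}

\begin{remark}
The proofs apply equally in dimension two, where $\chi_3$ is omitted. They also apply to the Dirichlet condition with a variable interior damping: replace $H^1(\Omega)$ by $H^1_0(\Omega)$ and drop the boundary terms.
\end{remark}

\section{The singularly perturbed problem}\label{s:limit}

We now turn to the model problem. Write $\mu=(\eps,g)\in[0,1]\times L^2(\Omega)$ and $|\mu-\mu_*|=|\eps-\eps_*|+\|g-g_*\|$. We display the dependence of $G=G_\eps$ on $\eps$. Set
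\begin{align*}
\mathcal K_\mu&=\{u\in L^\infty(\R;H^1):\ u=G_\eps(g-f(u))\},\\
\mathcal A_\mu&=\{(u(0),u_t(0)):\ u\in\mathcal K_\mu\}\subset H^1(\Omega)\times L^2(\Omega).
\end{align*}
For $\eps>0$, $\mathcal A_\mu$ is the union of the complete bounded orbits, which is the standard description of the global attractor. For $\eps=0$, it is the parabolic attractor, lifted as in \cite{GS} by adjoining the velocity $u_t=\Delta u-f(u)+g$. We omit the traces used there, since the $H^2\times H^1$ norm controls them. Let $S_\mu(t)$ denote the flow on $\mathcal A_\mu$.

\begin{theorem}\label{t:conj}
Suppose that the model problem has the Morse--Smale property at $\mu_*=(\eps_*,g_*)$, where $\eps_*=0$ is allowed. Then it has this property for all $\mu$ near $\mu_*$. For these $\mu$ there is a homeomorphism $\Xi_\mu:\mathcal A_{\mu_*}\to\mathcal A_\mu$ such that
\[
\Xi_\mu\circ S_{\mu_*}(t)=S_\mu(t)\circ\Xi_\mu\quad\text{for all }t\in\R,
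\]
and, with $C$ independent of $\mu$,
\begin{equation}\label{rate}
\sup_{\varphi\in\mathcal A_{\mu_*}}\|\Xi_\mu\varphi-\varphi\|_{H^2\times H^1}\le C|\mu-\mu_*| .
\end{equation}
\end{theorem}

\begin{corollary}\label{c:main}
Let $f$ be real analytic and satisfy \eqref{growth}, and let $\omega\Subset\Omega$ be any ball.
\begin{enumerate}
\item[(i)] For each $\eps\in[0,1]$, the Morse--Smale property holds for an open and dense set of $g$, both in $L^2(\Omega)$ and in $C_0^\infty(\overline\omega)$.
\item[(ii)] For an open and dense set of $g$ in either space, there are $\eps_0,C>0$ such that the following holds for $0<\eps\le\eps_0$. The flow on $\mathcal A_{(\eps,g)}$ is conjugate to the parabolic flow on $\mathcal A_{(0,g)}$, and the conjugacy is within $C\eps$ of the identity in $H^2\times H^1$. In particular, the symmetric Hausdorff distance between the two attractors is at most $C\eps$.
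\end{enumerate}
\end{corollary}

\begin{proof}
If $f'$ is not affine, then (A) holds, and we combine Theorems \ref{t:generic-g} and \ref{t:conj}. If $f'$ is affine, \eqref{growth} forces it to be a constant larger than $-\lambda$. There is then a single equilibrium, which is hyperbolic, and \eqref{energy} excludes connections. So Theorem \ref{t:conj} applies for every $g$.
\end{proof}

We begin with bounds that are uniform in $\eps$. For $g=0$ such bounds appear in \cite{GS}, and the use of the dissipation integral follows \cite{PZ}. Fix $\lambda_1\in(0,\lambda)$ with $\liminf_{|s|\to\infty}f(s)/s>-\lambda_1$. Choose $s_0$ such that $f(s)/s\ge-\lambda_1$ for $|s|\ge s_0$. We may assume that $\vartheta\ge\lambda$.

\begin{lemma}\label{l:unif}
For $u\in\mathcal K_\mu$,
\[
\sup_t\|u(t)\|_2+\int_\R\|u_t\|^2\dd t\le C .
\]
The constant depends only on $\Omega$, a bound for $\|g\|$, the constants in \eqref{growth}, and $\lambda_1,s_0,f(0),f'(0)$. Analyticity of $f$ is not needed.
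\end{lemma}

\begin{proof}
By \eqref{energy}, $\int_\R\|u_t\|^2\dd t<\infty$. Testing the equation with $u$ gives
\[
\frac{\dd}{\dd t}\Big(\eps\langle u_t,u\rangle+\frac12\langle\sB u,u\rangle\Big)+c\|u\|_1^2\le\eps\|u_t\|^2+C .
\]
Averaging over $(-T,0)$ and letting $T\to\infty$, we find times $t_n\to-\infty$ at which $\eps\|u_t\|^2+\|u\|_1^2\le C$. The energy in \eqref{energy} is nonincreasing and coercive. Hence $\sup_t\|u\|_1$ and $\int_\R\|u_t\|^2\dd t$ are bounded as claimed.

Let $w=u(\cdot+s)-u$ and $W=\vartheta+\int_0^1f'(u+\theta w)\dd\theta\ge0$. Then $w=G_\eps(\vartheta w-Ww)$, and \eqref{growth} gives
\[
|\langle W_tw,w\rangle|\le C\big(\|u_t(t)\|+\|u_t(t+s)\|\big)\|w\|_1^2 .
\]
By \eqref{N}, the function $\Lambda=N(w)+\langle Ww,w\rangle$ satisfies
\[
\Lambda'+\nu\Lambda\le C\big(\|u_t(t)\|^2+\|u_t(t+s)\|^2\big)\Lambda+C\|w\|^2 .
\]
Since $\Lambda$ is bounded on $\R$, Gr\"onwall's inequality from $-\infty$ yields $\Lambda\le C\int_\R\|w\|^2\dd t\le Cs^2$. Thus $\|u_t\|_1+\sqrt\eps\|u_{tt}\|\le C$. Elliptic regularity finishes the proof.
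\end{proof}

The elements of $\mathcal K_\mu$ are therefore bounded solutions. The bounds of Lemma \ref{l:reg} hold uniformly for $\mu$ near $\mu_*$, and $\mathcal K_\mu$ is compact for locally uniform convergence. By forward uniqueness and analyticity in time, the map $u\mapsto(u(0),u_t(0))$ is injective. It is thus a homeomorphism of $\mathcal K_\mu$ onto $\mathcal A_\mu$, and it carries time translation to the flow.

The limit sets of $u\in\mathcal K_\mu$ are connected and consist of equilibria, since $u_t\in L^2(Q)$. When all equilibria are hyperbolic, they are finite in number. In that case $u$ is an equilibrium or a connection.

\begin{proof}[Proof of Theorem \ref{t:conj}]
\emph{Step 1: an equation for trajectories.} Let $R$ be the uniform bound for $|u|$ given by Lemma \ref{l:unif}. By the choice of $\lambda_1$, there are points $s_\pm$ with $\pm s_\pm>\max\{R,s_0\}$ and $f'(s_\pm)>-\lambda_1$. Modify $f$ outside $[s_-,s_+]$ by cutting off $f''$ so quickly that $f'>-\lambda_1$ there. The constants in Lemma \ref{l:unif} are unchanged, and so are the sets $\mathcal K_\mu$. We may therefore assume that $f'$ and $f''$ are bounded.

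On $L^2_\ul$, define
\[
\Phi_\mu(\xi)=\xi+f(G_\eps\xi)-g,\qquad\Sigma_\mu=\Phi_\mu^{-1}(0).
\]
The sets $\Sigma_\mu$ are uniformly bounded. The map $G_\eps$ identifies $\Sigma_\mu$, with the topology of $L^2_{\rm loc}$, with $\mathcal K_\mu$. The operators $G_\eps:L^2_\ul\to L^6_\ul$ are uniformly bounded. Hence $D\Phi_\mu(\xi)=I+f'(G_\eps\xi)G_\eps$ is Lipschitz in $\xi$, uniformly in $\mu$.

Put $\varrho=|\mu-\mu_*|$. The resolvent identity reads
\[
G_{\eps_*}-G_\eps=(\eps-\eps_*)(\partial_tG_\eps)(\partial_tG_{\eps_*}).
\]
So this difference has norm $O(\varrho)$ on $L^2_\ul$. By interpolation, it has norm $O(\varrho^{1/4})$ from $L^2_\ul$ to $L^4_\ul$. On bounded sets, it follows that
\begin{equation}\label{close}
\|\Phi_\mu-\Phi_{\mu_*}\|_\ul\le C\varrho,\qquad\|D\Phi_\mu-D\Phi_{\mu_*}\|_{\mathcal L(L^2_\ul)}\le C\varrho^{1/4}.
\end{equation}

\emph{Step 2: uniform transversality.} We claim that there is $c>0$ such that, for $\mu$ near $\mu_*$ and $u\in\mathcal K_\mu$,
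\begin{equation}\label{below}
\|\psi+G_\eps^*(f'(u)\psi)\|_\ul\ge c\|\psi\|_\ul\quad\text{for all }\psi\in L^2_\ul .
\end{equation}
Otherwise there are $\mu_n\to\mu_*$, $u_n\in\mathcal K_{\mu_n}$ and $\|\psi_n\|_\ul=1$ for which the left side tends to zero. After translations in time, $\|\psi_n\|_{L^2((0,1)\times\Omega)}\ge1/2$. Along a subsequence, $u_n\to u\in\mathcal K_{\mu_*}$ locally uniformly and $\psi_n\to\psi$ weakly in $L^2_{\rm loc}$.

Since $G^*_{\eps_n}\to G^*_{\eps_*}$ in norm and $G^*_{\eps_*}$ is locally compact, $\psi_n\to\psi$ strongly in $L^2_{\rm loc}$. So $\psi\ne0$ and $D_V^*\psi=0$, where $V=f'(u)$. But $u$ is a hyperbolic equilibrium or a transverse connection. Hence $D_V^*$ is bounded below on $L^2(Q)$, and therefore on $L^2_\ul$ by Lemma \ref{l:local}. This contradiction proves \eqref{below}.

By Lemma \ref{l:local} again, \eqref{below} also holds in $L^2(Q)$, with a uniform constant. So $D_V$ is onto for every $u\in\mathcal K_\mu$. This is the Morse--Smale property at $\mu$.

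Moreover, for $\xi\in\Sigma_\mu$ and $D=D\Phi_\mu(\xi)$, the operator $(DD^*)^{-1}$ is local, with uniform constants. Thus $D^*(DD^*)^{-1}$ is a uniformly bounded right inverse of $D$ on $L^2_\ul$. For $\xi\in\Sigma:=\Sigma_{\mu_*}$, write
\[
D_\xi=D\Phi_{\mu_*}(\xi),\qquad J_\xi=D_\xi^*(D_\xi D_\xi^*)^{-1},\qquad\pi_\xi=I-J_\xi D_\xi .
\]
The operator $\pi_\xi$ is a projection onto $\ker D_\xi$, and its kernel is the range of $J_\xi$. In the notation of the Appendix, \eqref{G1} and H\"older's inequality give
\[
\|\one_i(D_\xi-D_{\xi'})\one_j\|\le C\|\xi-\xi'\|_\ul\,e^{-\nu|i-j|/2}.
\]
Hence $D_\xi$, $D_\xi^*$, $J_\xi$ and $\pi_\xi$ are Lipschitz in $\xi$, with values in $\mathcal L(L^2_\ul)$. They are equivariant under time translations.

\emph{Step 3: the conjugacy.} In Steps 3--5, all norms are those of $L^2_\ul$. We use the following fact several times. Suppose that $J$ is bounded by a fixed constant, that $\|I-D\Phi_\mu(\xi)J\|\le1/4$, and that $\Phi_\mu(\xi)$ is small. Then $\zeta\mapsto\zeta-\Phi_\mu(\xi+J\zeta)$ is a contraction of a ball of fixed small radius. In that ball there is thus a unique $\zeta$ with
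\begin{equation}\label{newton}
\Phi_\mu(\xi+J\zeta)=0,\qquad\text{and it satisfies}\qquad\|\zeta\|\le2\|\Phi_\mu(\xi)\| .
\end{equation}
By \eqref{close}, this applies to $\xi\in\Sigma$ and $J=J_\xi$. We define
\[
h(\xi)=\xi+J_\xi\zeta\in\Sigma_\mu .
\]
Then $\|h(\xi)-\xi\|\le C\varrho$. By uniqueness, $h$ commutes with time translations.

\emph{Step 4: bijectivity.} Suppose that $\xi+J_\xi\zeta=\xi'+J_{\xi'}\zeta'$, and let $v=\xi'-\xi=O(\varrho)$. Both points are zeros of $\Phi_{\mu_*}$, so $\|D_\xi v\|\le C\|v\|^2$. Also $\pi_\xi v=\pi_\xi(J_\xi-J_{\xi'})\zeta'$. Therefore
\[
\|v\|\le\|\pi_\xi v\|+\|J_\xi D_\xi v\|\le C\varrho\|v\| .
\]
For small $\varrho$ this gives $v=0$, so $h$ is injective.

Let $\tilde\xi\in\Sigma_\mu$. Apply \eqref{newton} to $\Phi_{\mu_*}$, using the right inverse of $D\Phi_\mu(\tilde\xi)$ from Step 2. We obtain $\xi_0\in\Sigma$ with $\|\tilde\xi-\xi_0\|\le C\varrho$. Given $\xi_n\in\Sigma$, put $k_n=\pi_{\xi_n}(\tilde\xi-\xi_n)$. Then $\Phi_{\mu_*}(\xi_n+k_n)=O(\|k_n\|^2)$. So \eqref{newton} provides $\xi_{n+1}\in\Sigma$ with
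\[
\xi_{n+1}=\xi_n+k_n+O(\|k_n\|^2).
\]
The next error satisfies
\begin{align*}
\|k_{n+1}\|&\le\|\pi_{\xi_n}(\tilde\xi-\xi_{n+1})\|+\|(\pi_{\xi_{n+1}}-\pi_{\xi_n})(\tilde\xi-\xi_{n+1})\|\\
&\le C\|k_n\|\big(\|k_n\|+\|\tilde\xi-\xi_{n+1}\|\big).
\end{align*}
For small $\varrho$, induction gives $\|k_n\|\le2^{-n}\|k_0\|$ and $\|\tilde\xi-\xi_n\|\le C\varrho$. Thus $\xi_n$ converges to some $\xi\in\Sigma$ with $\pi_\xi(\tilde\xi-\xi)=0$. This means that $\tilde\xi=\xi+J_\xi\zeta$, with $\zeta=D_\xi(\tilde\xi-\xi)=O(\varrho)$. By uniqueness, $\tilde\xi=h(\xi)$.

\emph{Step 5: continuity.} Let $\xi_n\to\xi$ in $\Sigma$, for the topology of $L^2_{\rm loc}$. Write $h(\xi_n)=\xi_n+D_{\xi_n}^*\psi_n$, where $\|\psi_n\|\le C\varrho$. Any subsequence has a further subsequence along which $h(\xi_n)\to\tilde\xi\in\Sigma_\mu$ and $\psi_n\to\psi$ weakly in $L^2_{\rm loc}$. The potentials converge locally uniformly, so
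\[
\tilde\xi=\xi+D_\xi^*\psi=\xi+J_\xi(D_\xi D_\xi^*\psi).
\]
By uniqueness, $\tilde\xi=h(\xi)$. Thus $h$ is a continuous bijection of compact metric spaces. It induces the homeomorphism $\Xi_\mu$.

\emph{Step 6: the estimate.} Let $u=G_{\eps_*}\xi$ and $\tilde u=G_\eps h(\xi)$. Then $\tilde u-u=G_\eps\phi$, where
\[
\phi=h(\xi)-\xi+(\eps_*-\eps)u_{tt}=g-g_*-f(\tilde u)+f(u)+(\eps_*-\eps)u_{tt}.
\]
The first expression gives $\|\phi\|_\ul\le C\varrho$. By \eqref{G1}, $\tilde u-u$ and its time derivative are $O(\varrho)$ in $L^2_\ul$. All time derivatives of $u$ and $\tilde u$ are uniformly bounded, so the second expression gives $\|\phi_t\|_\ul\le C\varrho$. Now \eqref{rate} follows from \eqref{G2}.
\end{proof}

\begin{remark}
The order $\eps$ for the conjugacy in Corollary \ref{c:main}(ii) is optimal as soon as the parabolic attractor contains a nonconstant trajectory $u$. Suppose that $\tilde u\in\mathcal K_{(\eps,g)}$ and that $w=\tilde u-u$ satisfies $\sup_t\|w\|=o(\eps)$. Then
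\[
\tilde u_{tt}=-\eps^{-1}\big(w_t-\Delta w+f(\tilde u)-f(u)\big)\to0
\]
in the sense of distributions. Hence $u_{tt}=0$, and the bounded function $u$ is constant in time.
\end{remark}

We close with three questions that our method does not answer.
\begin{itemize}
\item Does Theorem \ref{t:generic-g} hold for $\eps>0$ and a fixed nonlinearity that is only smooth?
\item Is it enough to perturb a source located on $\Gamma$?
\item For $\eps>0$ and $g=0$, is the Morse--Smale property generic with respect to the domain?
\end{itemize}

\section{Appendix}

Let $\one_j$ be multiplication by the indicator of $[j,j+1)\times\Omega$, for $j\in\mathbb Z$. A bounded operator $T$ on $L^2(Q)$ is \emph{local} if
\[
\|\one_iT\one_j\|\le Me^{-\nu|i-j|}
\]
for some $M,\nu>0$. Local operators form an algebra that is stable under taking adjoints. They act boundedly on $L^2_\ul$, and they preserve exponential decay at $+\infty$ and at $-\infty$. The next lemma is the usual argument of Combes and Thomas \cite{CT}.

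\begin{lemma}\label{l:local}
Let $T$ be local, and suppose that $\|T\psi\|\ge c\|\psi\|$ on one of the spaces $L^2(Q)$, $L^2_\ul$. Then there are $C,\eta>0$, depending only on $M,\nu,c$, such that
\begin{equation}\label{ct}
\|\one_j\psi\|_{L^2(Q)}^2\le C\sum_ie^{-2\eta|i-j|}\|\one_iT\psi\|_{L^2(Q)}^2\quad\text{for all }\psi\in L^2_\ul,\ j\in\mathbb Z .
\end{equation}
Consequently, $T$ is bounded below on both spaces. If $T$ is invertible on $L^2(Q)$, then $T^{-1}$ is local, with constants depending only on $M,\nu,c$.
\end{lemma}

\begin{proof}
We use the equivalent norm $\sup_i\|\one_i\psi\|_{L^2(Q)}$ on $L^2_\ul$. Let $\rho=\sum_ie^{-\eta|i-j|}\one_i$. On either space, the operator $\rho T\rho^{-1}-T$ has norm at most
\[
M\sum_{k\in\mathbb Z}e^{-\nu|k|}\big(e^{\eta|k|}-1\big).
\]
This is at most $c/2$ for small $\eta$. In the space where the lower bound is assumed, we get
\[
c\|\rho\psi\|\le\|T\rho\psi\|\le\|\rho T\psi\|+\tfrac c2\|\rho\psi\| .
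\]
This implies \eqref{ct}. Summing over $j$, or taking the supremum, gives the two lower bounds. Applying \eqref{ct} to $\psi=T^{-1}\one_kh$ shows that $T^{-1}$ is local.
\end{proof}

\end{document}
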